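\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,mathrsfs}

\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\P{\mathscr{P}}
\def\Ho{\mathrm{H}}
\def\lam{\lambda}
\def\eps{\varepsilon}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\gen}[1]{\langle #1 \rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\begin{document}

\title[Undecidability of equidecomposability by translates]
{Undecidability of equidecomposability of polytopes by translates along a subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}


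\begin{abstract}
We construct a finitely generated subgroup $L$ of $\R^3$ such that no algorithm decides whether a given polytope is equidecomposable with the unit cube by translations from $L$. In the plane, we give a complete system of invariants for every dense subgroup, and show that the decision problem, with the subgroup as part of the input, is equivalent to Hilbert's tenth problem over $\Q$. We also prove that the Hadwiger functionals are complete for almost every subgroup of $\R^d$ with $n>d$ generators.
\end{abstract}

\maketitle

% =========================================================

\section{Introduction}

In this paper a \emph{polytope} in $\R^d$ is any finite union of $d$-dimensional simplices, and a \emph{polygon} is a polytope in $\R^2$. No convexity or connectedness is assumed. A vector is called \emph{algebraic} if its coordinates are algebraic numbers. An \emph{algebraic polytope} is one given by a finite list of simplices with algebraic vertices, so it can serve as the input of an algorithm.

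Let $L$ be a subgroup of $\R^d$. Two polytopes $A$ and $B$ are \emph{$L$-equidecomposable}, written $A \sim_L B$, if there are finitely many polytopes $A_j$ and vectors $\lam_j \in L$ such that $A = \bigcup A_j$ and $B = \bigcup (A_j + \lam_j)$, where in each union the pieces have disjoint interiors.

\subsection{}
We study the following version of Hilbert's third problem:

\emph{Given a subgroup $L$ of $\R^d$, is there an effective criterion for two polytopes to be $L$-equidecomposable?}

For $L=\R^d$ the answer is classical. The polytopes must have the same \emph{Hadwiger functionals}, and this condition is also sufficient. The sufficiency is due to Hadwiger and Glur \cite{HG51} for $d=2$, to Hadwiger \cite{Had68} for $d=3$, and to Jessen and Thorup \cite{JT78} and Sah \cite{Sah79} in general.

Finitely generated subgroups arise in the study of bounded remainder sets \cite{GL15} and of cut-and-project sets \cite{Gre24}. Grepstad and Lev adapted the Hadwiger functionals to an arbitrary subgroup $L$, and asked whether they still characterize equidecomposability \cite[Section 7.1]{GL15}. Lev and Liu \cite{LL19} proved that they do if $L$ is a lattice, and so obtained an effective criterion in that case. They left open the problem for a general subgroup.

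Our main result is that in dimensions three and higher no effective criterion exists, even for a single finitely generated group.

\begin{thm}
\label{thmMain}
For every $d \geq 3$ there is a subgroup $L$ of $\R^d$, which contains $\Z^d$ and is generated by finitely many algebraic vectors, such that no algorithm decides whether a given algebraic polytope $A$ is $L$-equidecomposable with the cube $[0,1]^d$.

This remains true if $A$ is known to have the same volume and the same Hadwiger functionals with respect to $L$ as the cube.
\end{thm}

So the Hadwiger functionals are not complete for this group, and they cannot be completed by any invariants whose equality can be checked effectively. By contrast, equidecomposability of algebraic polytopes in $\R^3$ under the group of all rigid motions is decidable \cite{Kre08}.

\subsection{}
In the plane the problem has a complete solution. To state it we first recall the functionals of \cite{GL15, LL19}.

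An \emph{$r$-flag} $\Phi$ $(0 \leq r \leq d)$ is a chain of affine subspaces $V_r \subset \cdots \subset V_d = \R^d$ with $\dim V_j = j$, where for each $j<d$ one side of $V_j$ in $V_{j+1}$ is marked as positive. The jump of the indicator function of $A$ across $V_{d-1}$ is a function defined a.e.\ on $V_{d-1}$. Take the jump of this function across $V_{d-2}$, continue down to $V_r$, and integrate over $V_r$ (or evaluate, if $r=0$). The Hadwiger functional $H_\Phi(A,L)$ is the sum of the numbers obtained in this way from all the distinct flags $\Phi + \lam$, $\lam \in L$. For $r=d$ it is the volume. These functionals are additive and $L$-invariant. They are called \emph{complete} for $L$ if any two polytopes on which they agree are $L$-equidecomposable.

All exterior powers below are taken over $\Z$. Let $D(L)$ be the subgroup of $\Lambda^d L$ generated by the products $\lam_1 \wedge \cdots \wedge \lam_d$ of vectors from $L$ that are linearly dependent over $\R$.

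Now let $d=2$, and suppose that
\begin{equation}
\label{eq:had}
H_\Phi(A,L) = H_\Phi(B,L) \quad \text{for all $0$-flags and $1$-flags $\Phi$.}
\end{equation}
We will see that the difference of the oriented boundaries can then be written, up to subdivision and cancellation of segments, as a finite sum
\begin{equation}
\label{eq:pairing}
\partial A - \partial B = \sum_j \big( [p_j, q_j] - [p_j + \lam_j, q_j + \lam_j] \big), \quad \lam_j \in L.
\end{equation}
We define
\[
\Theta(A,B) = \frac12 \sum_j (q_j - p_j) \wedge \lam_j .
\]
This element of $\Lambda^2 \R^2$ turns out to lie in $\Lambda^2 L$, and its class modulo $D(L)$ does not depend on the choice of \eqref{eq:pairing}. It refines the difference of the areas, which is its image under the determinant.

\begin{thm}
\label{thmPlane}
Let $L$ be a dense subgroup of $\R^2$. Two polygons $A$ and $B$ are $L$-equidecomposable if and only if \eqref{eq:had} holds and $\Theta(A,B) \in D(L)$.
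\end{thm}

The next result determines how effective this criterion is. \emph{Hilbert's tenth problem over $\Q$} is the problem of deciding whether a given system of polynomial equations with rational coefficients has a rational solution.

\begin{thm}
\label{thmTenth}
Consider dense subgroups $L$ of $\R^2$ generated by finitely many algebraic vectors.
\begin{enumerate}
\item For each fixed $L$, there is an algorithm which decides whether two given algebraic polygons are $L$-equidecomposable.
\item If the generators of $L$ are part of the input, then the problem is Turing equivalent to Hilbert's tenth problem over $\Q$.
\end{enumerate}
\end{thm}

The recent preprint \cite{Ope26} gives a negative solution to Hilbert's tenth problem over $\Q$, which makes the problem in (ii) undecidable. None of our proofs depends on that work.

\subsection{}
The groups responsible for these phenomena are exceptional. For a typical finitely generated group, in any dimension, the question of Grepstad and Lev has an affirmative answer.

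\begin{thm}
\label{thmGeneric}
Let $L \subset \R^d$ be generated by the columns of a $d \times n$ matrix, $n>d$, whose $d \times d$ minors are linearly independent over $\Q$. Then the Hadwiger functionals are complete for $L$. In particular, this holds for almost every $d \times n$ matrix.
\end{thm}

\subsection{}
Our framework is the homological description of scissors congruence due to Dupont and Sah, see \cite{Dup01} and, for recent applications to restricted groups of motions, \cite{KLMMS24}. Exterior powers of the stabilizers of affine subspaces also govern the cohomology of cut-and-project patterns \cite{FHK02, GHK13}. In particular, quotients like $\Lambda^2 L / D(L)$ and their torsion appear there for finitely many prescribed directions, and Section \ref{secClass} is close in method to those computations.

In our problem all directions are allowed, and this is the source of undecidability. The directions that matter are those of the lines $\ell$ for which $L \cap \ell$ has rank at least two. We show in Section \ref{secExamples} that these lines can be made to correspond to the rational points of any intersection of quadrics. In $\R^3$, each linear relation among the groups $\Lambda^2(L \cap \ell)$ gives rise to a pair of polytopes. Up to a factor of $6$, the pair is equidecomposable exactly when the relation is a sum of relations among coplanar lines. In Section \ref{secMain} we prove this, and choose the quadrics so that the relations among coplanar lines imitate multiplication by the generators of a matrix group.

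% =========================================================

\section{Examples}
\label{secExamples}

In this section we attach a group of translations to a system of quadratic equations, and illustrate Theorem \ref{thmPlane} on these groups. The same construction will be used for Theorem \ref{thmMain}.

\subsection{}
\label{secQuadrics}
Let $d \in \{2,3\}$ and $n>d$. Consider finitely many rational quadratic forms in $n$ variables, given by symmetric matrices $Q_i$, and let $X \subset \Q^n$ be the set of their common zeros. Let $N$ be the group of symmetric integer $n \times n$ matrices $m$ such that $\tr(Q_i m) = 0$ for all $i$. A vector $w \in \Z^n$ lies in $X$ if and only if $ww^{T} \in N$.

Choose a $d \times n$ matrix $M$ and a vector $\theta \in \R^n$ whose $(d+1)n$ entries are the real cube roots of distinct primes. By a theorem of Besicovitch \cite{Bes40},
\begin{equation}
\label{eq:generic}
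\begin{gathered}
\text{no nonzero rational polynomial of degree at most two}\\
\text{in each variable vanishes at $(M,\theta)$.}
\end{gathered}
\end{equation}
We define
\[
L = \{ M(f + m\theta) : f \in \Z^n, \ m \in N \}.
\]

\begin{lem}
\label{lemLines}
The group $L$ has the following properties.
\begin{enumerate}
\item It is dense in $\R^d$, and $(f,m) \mapsto M(f+m\theta)$ is an isomorphism from $\Z^n \oplus N$ onto $L$.
\item If $w_1, \dots, w_r \in \Q^n$ are linearly independent and $r \leq d$, then $Mw_1, \dots, Mw_r$ are linearly independent over $\R$.
\item For a line $\ell$ through the origin, $L \cap \ell$ has rank at least two if and only if $\ell = \R Mw$ for a primitive vector $w \in X \cap \Z^n$. In this case $Mw$ and $Mww^T\theta$ form a basis of $L \cap \ell$.
\end{enumerate}
\end{lem}

\begin{proof}
The injectivity in (i), and part (ii), follow from \eqref{eq:generic} applied to a coordinate and to an $r \times r$ minor respectively. Also by \eqref{eq:generic}, the $d \times d$ minors of the first $d+1$ columns of $M$ are independent over $\Q$. So these columns generate a dense group, by Kronecker's theorem.

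If $w \in X \cap \Z^n$ is nonzero, then $Mw$ and $Mww^T\theta$ are parallel vectors in $L$, and they are independent over $\Z$ by (i).

Conversely, suppose that $L \cap \ell$ has rank at least two. To each element $M(f+m\theta)$ of $L \cap \ell$ attach the vector of polynomials $f+mt$, where $t=(t_1, \dots, t_n)$ are indeterminates. If $\phi$ and $\psi$ are two such vectors, then
\[
\sum_{i,j} M_{1i} M_{2j} \big( \phi_i(\theta) \psi_j(\theta) - \phi_j(\theta) \psi_i(\theta) \big) = 0,
\]
so \eqref{eq:generic} gives $\phi_i \psi_j = \phi_j \psi_i$ identically. By unique factorization in $\Q[t]$, all these vectors are polynomial multiples of one vector $w \in \Q[t]^n$ with coprime entries. They have degree at most one. Hence if $w$ were nonconstant, all the multipliers would be constants, and $L \cap \ell$ would have rank one.

So we may take $w$ to be a primitive vector in $\Z^n$. For each element of $L \cap \ell$, the vector $f$ and all the columns of $m$ are then multiples of $w$. Since $m$ is symmetric and $w$ is primitive, we get $f \in \Z w$ and $m \in \Z ww^T$. Some element has $m \neq 0$, so $w \in X$. This proves (iii).
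\end{proof}

By (i), the map $f \otimes m \mapsto Mf \wedge Mm\theta$ identifies $\Z^n \otimes N$ with a subgroup of $\Lambda^2 L$. We regard the elements of this subgroup as tensors in $(\Z^n)^{\otimes 3}$. Then for $\ell$ and $w$ as in (iii) we have
\begin{equation}
\label{eq:cubes}
\Lambda^2 (L \cap \ell) = \Z \, w^{\otimes 3}.
\end{equation}
In particular, if $d=2$ then $D(L)$ is generated by the tensors $w^{\otimes 3}$, $w \in X \cap \Z^n$.

Let $e_1, \dots, e_n$ be the standard basis of $\Z^n$, and put
\[
\tau = 8 \sum_{\sigma \in S_3} e_{\sigma(1)} \otimes e_{\sigma(2)} \otimes e_{\sigma(3)} .
\]
For every $v \in \Z^n$ we have
\begin{equation}
\label{eq:polar}
\sum_{\eps \in \{\pm1\}^3} \eps_1 \eps_2 \eps_3 \, (\eps_1 e_1 + \eps_2 e_2 + \eps_3 e_3 + v)^{\otimes 3} = \tau,
\end{equation}
because only those terms of the expansion that are odd in each $\eps_j$ survive the summation.

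\subsection{}
\label{secTorsion}
Let $d=2$. Every $\eta \in \Lambda^2 L$ is congruent modulo $D(L)$ to $\Theta(A,B)$ for some algebraic polygons satisfying \eqref{eq:had}. Indeed, write $\eta = \sum a_j \wedge b_j$ with $a_j, b_j \in L$. Let $A$ be a disjoint union of $L$-translates of the parallelograms spanned by the positively oriented pairs $(a_j,b_j)$, and form $B$ in the same way from the negatively oriented pairs. Then take for \eqref{eq:pairing} the pairing of opposite sides.

For example, take $n=3$ and no equations, and let
\[
\eta = e_1 \otimes e_1 \otimes e_2 + e_1 \otimes e_2 \otimes e_1 + e_2 \otimes e_1 \otimes e_1 .
\]
In each tensor $w^{\otimes 3}$ the coefficients $w_1^2 w_2$ and $w_1 w_2^2$ have the same parity, so $\eta \notin D(L)$. On the other hand,
\[
2\eta = (e_1+e_2)^{\otimes 3} - (e_1-e_2)^{\otimes 3} - 2 e_2^{\otimes 3} \in D(L).
\]
By Theorem \ref{thmPlane}, $A$ and $B$ are not $L$-equidecomposable, although two disjoint $L$-translates of $A$ are $L$-equidecomposable with two disjoint $L$-translates of $B$. Hence no system of real-valued additive invariants is complete for this group.

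\subsection{}
\label{secReduction}
Next we reduce Hilbert's tenth problem over $\Q$ to the problem in Theorem \ref{thmTenth}(ii). After introducing new unknowns, we may assume that the given equations have degree at most two. Homogenize them to quadratic forms in variables $y_0, \dots, y_k$, so that the system is solvable if and only if these forms have a common rational zero with $y_0 \neq 0$. Add seven variables and the form
\[
x_1^2 + x_2^2 + x_3^2 + z_1^2 + z_2^2 + z_3^2 + z_4^2 - y_0^2 .
\]
Let $L \subset \R^2$ be the resulting group, where $x_1, x_2, x_3$ are taken as the first three coordinates. No form contains a term $x_i x_j$ with $i \neq j$, so $\tau \in \Z^n \otimes N$.

If the system has no solution, then $x=0$ at every point of $X$, and hence $\tau \notin D(L)$. If it has a solution, we may scale $y$ to be integral with $y_0 \geq 2$, and write $y_0^2 - 3$ as a sum of four squares $z_j^2$. The eight points $(\pm1, \pm1, \pm1, z, y)$ then lie in $X$, and \eqref{eq:polar} gives $\tau \in D(L)$. So by Theorem \ref{thmPlane}, the polygons obtained from $\eta=\tau$ as in Section \ref{secTorsion} are $L$-equidecomposable if and only if the system is solvable.

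% =========================================================

\section{Preliminaries}

From now on $L$ is an arbitrary subgroup of $\R^d$, unless stated otherwise.

\subsection{Notation}
A \emph{flat} is an affine subspace. For a flat $F$, we denote by $L_F$ the group of vectors in $L$ that are parallel to $F$. If $\dim F = r$, then the oriented $r$-dimensional volume defines a homomorphism $\det : \Lambda^r L_F \to \R$. Note that $D(L)$ is the sum of the groups $\Lambda^d L_F$ over all hyperplanes $F$.

Exterior powers of torsion-free abelian groups are torsion-free, and an inclusion of such groups induces inclusions of their exterior powers.

\subsection{The polytope group}
Let $[A]$ denote the indicator function of a polytope $A$, considered up to a null set. These functions generate an abelian group $\P$. We write $\P_L$ for its quotient by the subgroup generated by all $[A] - [A+\lam]$, $\lam \in L$. The Hadwiger functionals extend to homomorphisms on $\P_L$. The corresponding groups inside a flat $F$ are denoted by $\P(F)$ and $\P(F)_{L_F}$. For a point, both are $\Z$.

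We need Zylev's cancellation theorem \cite{Zyl65} for dense groups of translations, and include the usual proof. Sets are treated here up to null sets.

\begin{lem}
\label{lemZylev}
Assume that $L$ is dense, and let $A,B$ be polytopes.
\begin{enumerate}
\item If $\vol(A) < \vol(B)$, then $A$ is $L$-equidecomposable with a polytope contained in $B$.
\item We have $A \sim_L B$ if and only if $[A] = [B]$ in $\P_L$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Consider the grid of parallelepipeds spanned by a basis of $\R^d$ made of short vectors from $L$. If the vectors are short enough, fewer cells meet $A$ than are contained in $B$. Move the former cells to distinct cells of the latter kind.

(ii) The ``only if'' part is clear. If $[A]=[B]$ in $\P_L$, then there are polytopes $Z_j$ and vectors $\lam_j \in L$ with $[A] + \sum [Z_j] = [B] + \sum [Z_j + \lam_j]$ in $\P$. After a common subdivision, both sides consist of the same cells with the same multiplicities. Hence $A \cup Z \sim_L B \cup Z$, where $Z$ is a union of $L$-translates of the $Z_j$ that are disjoint from each other and from $A \cup B$.

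We may assume that $\vol(A) = \vol(B) > 0$. By cutting $Z$ into small pieces and cancelling them one at a time, we may also assume that $2\vol(Z) < \vol(B)$. Put $T = B \cup Z$, and let $Z' \subset T$ be the image of $Z$ under the equidecomposition. By (i) there is $Z'' \subset T \setminus (Z \cup Z')$ with $Z'' \sim_L Z$. Exchanging $Z''$ first with $Z'$ and then with $Z$ gives
\[
A \sim_L T \setminus Z' \sim_L T \setminus Z'' \sim_L T \setminus Z = B. \qedhere
\]
\end{proof}

\subsection{Chains}
Let $C_n$ be the free abelian group on all tuples $(p_0, \dots, p_n)$ of points in $\R^d$, with the usual simplicial boundary map $\partial$. Let $K$ be the quotient complex in which tuples that differ by a translation from $L$ are identified. Since $C$ is a free resolution of $\Z$ over $\Z[L]$, the homology of $K$ is the group homology of $L$. Hence
\[
\Ho_n(K) = \Lambda^n L,
\]
see \cite[Sections V.5--V.6]{Bro82}. The product $\lam_1 \wedge \cdots \wedge \lam_n$ is represented, for any point $p$, by the cycle
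\begin{equation}
\label{eq:shuffle}
\sum_{\sigma \in S_n} \sgn(\sigma) \, \big(p, \ p + \lam_{\sigma(1)}, \ \dots, \ p + \lam_{\sigma(1)} + \cdots + \lam_{\sigma(n)} \big).
\end{equation}
The homomorphism $W : K_n \to \Lambda^n \R^d$ given by
\[
W(p_0, \dots, p_n) = (p_1 - p_0) \wedge \cdots \wedge (p_n - p_0)
\]
vanishes on boundaries. Evaluating it on \eqref{eq:shuffle}, we see that
\begin{equation}
\label{eq:class}
\text{the homology class of an $n$-cycle $z$ in $K$ is $W(z)/n!$.}
\end{equation}

The tuples contained in a flat $F$ span a subcomplex $K(F)$ of $K$, which depends only on the $L$-orbit of $F$. It is the same construction applied to the pair $(F, L_F)$, so $\Ho_n(K(F)) = \Lambda^n L_F$. If $F$ passes through the origin, then the tuples of points of $L_F$ span a smaller subcomplex $K'(F)$, which has the same homology for the same reason. Inclusions between these complexes induce the natural inclusions of exterior powers.

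Let $K^{(j)}$ be the subcomplex spanned by the tuples that lie in some flat of dimension $j$, and put $K^{(-1)}=0$. A tuple has a unique affine hull, so
\begin{equation}
\label{eq:split}
K^{(j)} / K^{(j-1)} = \bigoplus_F K(F) / K(F)^{(j-1)},
\end{equation}
where $F$ runs through representatives of the $L$-orbits of $j$-dimensional flats.

\subsection{Polytopes as chains}
Define $\chi : C_d \to \P$ by sending a tuple to its convex hull, taken with the sign of its orientation, and to zero if the tuple lies in a hyperplane. By \cite[Theorem 2.10]{Dup01}, $\chi$ is surjective, and its kernel is generated by the boundaries and the tuples that lie in hyperplanes. Passing to the quotient by $L$, we obtain an isomorphism
\begin{equation}
\label{eq:dupont}
\chi : \Ho_d(K / K^{(d-1)}) \to \P_L .
\end{equation}

Two homomorphisms arise from \eqref{eq:dupont}. The first is the natural map
\[
\Pi : \Lambda^d L = \Ho_d(K) \to \P_L .
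\]
By \eqref{eq:shuffle}, it sends $\lam_1 \wedge \cdots \wedge \lam_d$ to the parallelepiped spanned by these vectors, multiplied by the sign of their determinant. Thus $\vol \circ \, \Pi = \det$, and $\Pi$ vanishes on $D(L)$.

The second is the boundary map into $\Ho_{d-1}(K^{(d-1)} / K^{(d-2)})$. By \eqref{eq:split}, and by \eqref{eq:dupont} applied in hyperplanes, it takes the form
\[
\delta : \P_L \to \bigoplus_F \P(F)_{L_F},
\]
where $F$ runs through representatives of the orbits of hyperplanes. Up to a sign fixed by orientations, the component $\delta_F P$ is the sum of the jumps of $P$ across the distinct hyperplanes $F+\lam$, each translated back by $-\lam$. It suffices to check this for a simplex, where it is clear. Consequently, if $\Phi$ is a flag with $V_{d-1} = F$, and $\Phi'$ is the flag in $F$ obtained by omitting $V_d$, then
\begin{equation}
\label{eq:recursion}
H_\Phi(P,L) = \pm H_{\Phi'}(\delta_F P, L_F).
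\end{equation}

% =========================================================

\section{Complete systems of invariants}
\label{secClass}

\subsection{}
Theorems \ref{thmPlane} and \ref{thmGeneric} are consequences of the following result.

\begin{thm}
\label{thmClass}
Assume that $\det : \Lambda^r L_U \to \R$ is injective for every linear subspace $U$ of dimension $r$, $1 \leq r \leq d-1$. Then the kernel of $\Pi$ is $D(L)$. The image of $\Pi$ consists of the elements $P \in \P_L$ such that $H_\Phi(P,L) = 0$ for every $r$-flag $\Phi$ with $0 \leq r \leq d-1$.
\end{thm}

We first deduce the two theorems.

\begin{proof}[Proof of Theorem \ref{thmPlane}]
For $d=2$ the assumption of Theorem \ref{thmClass} always holds. Condition \eqref{eq:had} is necessary for $A \sim_L B$, so assume it, and put $P = [A]-[B]$. By Theorem \ref{thmClass}, $P$ is an integer combination of parallelograms spanned by vectors from $L$ and of elements $[Z]-[Z+\lam]$. Hence a representation \eqref{eq:pairing} exists.

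Take any such representation, and regard its right hand side as a chain $b \in C_1$. Then $\partial b=0$, since the endpoints cancel in the boundary of a polygon. Let
\[
z = \sum_j \big( (0,p_j,q_j) - (0, p_j + \lam_j, q_j + \lam_j) \big),
\]
so that $\partial z = b$. The functions $\chi(z)$ and $P$ have bounded support and the same jump across every line, so they are equal. Since $b$ vanishes in $K$, the chain $z$ is a cycle there. By \eqref{eq:class}, its class is
\[
\frac12 \sum_j \big( p_j \wedge q_j - (p_j + \lam_j) \wedge (q_j + \lam_j) \big) = \Theta(A,B).
\]
Thus $\Theta(A,B) \in \Lambda^2 L$, and $P = \Pi(\Theta(A,B))$ in $\P_L$. As $\ker \Pi = D(L)$, the class of $\Theta(A,B)$ modulo $D(L)$ is determined by $P$, and it is zero if and only if $P=0$ in $\P_L$. It remains to apply Lemma \ref{lemZylev}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmGeneric}]
The group $L$ is dense by Kronecker's theorem, and the hypothesis implies that $\det$ is injective on $\Lambda^d L$. Hence any $d$ or fewer vectors in $L$ that are independent over $\Z$ are independent over $\R$. So if $\dim U = r \leq d-1$, then either $L_U$ is a lattice in $U$, or its rank is less than $r$. In both cases the assumption of Theorem \ref{thmClass} holds.

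If all the Hadwiger functionals of $A$ and $B$ agree, then $[A]-[B] = \Pi(\eta)$ for some $\eta \in \Lambda^d L$. Since $\det \eta = \vol(A) - \vol(B) = 0$, we get $\eta=0$, and Lemma \ref{lemZylev} gives $A \sim_L B$. The last assertion holds because the minors are linearly independent as polynomials in the entries.
\end{proof}

\subsection{}
We turn to the proof of Theorem \ref{thmClass}.

\begin{lem}
\label{lemVanish}
Under the assumption of Theorem \ref{thmClass}, we have $\Ho_n(K(G)^{(j)}) = 0$ for every flat $G$, including $G=\R^d$, whenever $-1 \leq j \leq d-2$ and $n>j$.
\end{lem}

\begin{proof}
We use induction on $j$, the case $j=-1$ being trivial. Let $F$ be a flat of dimension $j \geq 0$, and let $U$ be a linear subspace of dimension $j+1$ that contains the directions of $F$. The determinant of $U$ vanishes on $\Lambda^{j+1} L_F$, so this group is zero. Hence $\Lambda^n L_F = 0$ for all $n>j$. In the exact sequence
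\[
\Lambda^n L_F \to \Ho_n \big( K(F)/K(F)^{(j-1)} \big) \to \Ho_{n-1} \big( K(F)^{(j-1)} \big)
\]
the last term is zero by the inductive hypothesis, so the middle term is zero too. By \eqref{eq:split} applied in $G$, we get $\Ho_n(K(G)^{(j)} / K(G)^{(j-1)}) = 0$. Since also $\Ho_n(K(G)^{(j-1)}) = 0$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmClass}]
By \eqref{eq:dupont} there is an exact sequence
\[
\Ho_d(K^{(d-1)}) \to \Lambda^d L \xrightarrow{\ \Pi\ } \P_L \to \Ho_{d-1}(K^{(d-1)}).
\]
Let $F$ run through representatives of the orbits of hyperplanes, and consider the maps
\[
\bigoplus_F \Ho_d(K(F)) \to \Ho_d(K^{(d-1)}) \to \bigoplus_F \Ho_d \big( K(F)/K(F)^{(d-2)} \big).
\]
By Lemma \ref{lemVanish}, $\Ho_d(K^{(d-2)}) = 0$ and $\Ho_{d-1}(K(F)^{(d-2)}) = 0$. So the second map is injective, and the composition is surjective. The first map is therefore surjective, which gives $\ker \Pi = \sum_F \Lambda^d L_F = D(L)$.

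Next, since $\Ho_{d-1}(K^{(d-2)}) = 0$, the group $\Ho_{d-1}(K^{(d-1)})$ injects into the target of $\delta$. Hence the image of $\Pi$ is $\ker \delta$. By \eqref{eq:recursion}, the functionals $H_\Phi$ with $r \leq d-1$ vanish on $\ker\delta$.

Conversely, suppose that these functionals vanish at $P$. By \eqref{eq:recursion}, all the Hadwiger functionals of $\delta_F P$ vanish, including its volume. For $d=1$ this says that $\delta_F P = 0$. For $d>1$ we use induction on $d$. The pair $(F,L_F)$ satisfies the assumption of the theorem, so $\delta_F P$ is the image of some $\eta \in \Lambda^{d-1} L_F$. Then $\det \eta = 0$, and our assumption gives $\eta=0$. Thus $\delta P = 0$.
\end{proof}

\subsection{}
We can now settle the decision problem in the plane.

\begin{proof}[Proof of Theorem \ref{thmTenth}]
All the data lie in a number field, so a basis of $L$ can be computed. Condition \eqref{eq:had} is decidable. Indeed, only the finitely many flags coming from edges and vertices matter, and whether two flags are $L$-translates is a system of linear equations in integers.

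Suppose that \eqref{eq:had} holds. For fixed vectors $\lam_j$, condition \eqref{eq:pairing} on the points $p_j,q_j$ is semialgebraic with algebraic coefficients. So there is a representation \eqref{eq:pairing} with algebraic points. We find one by search, and compute $\Theta(A,B)$. By Theorem \ref{thmPlane}, it remains to test membership in $D(L)$. This is a subgroup of $\Lambda^2 L$, so it is finitely generated. For fixed $L$ we can build its generators into the algorithm, which proves (i).

One direction of (ii) was proved in Section \ref{secReduction}. For the other, we must compute generators of $D(L)$ using an oracle for Hilbert's tenth problem over $\Q$. Identify $L$ with $\Z^m$. The condition $\det(a,b)=0$ becomes a finite system of bilinear equations with rational coefficients, and $D(L)$ is generated by the products $a \wedge b$ over its integer solutions. Let $D'$ be the subgroup generated by the products found so far, and let $\Z_{(p)}$ denote the ring of rationals with denominator prime to $p$. Clearing denominators shows that $D' \neq D(L)$ if and only if one of the following holds:
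\begin{itemize}
\item[(a)] there is a solution $a,b \in \Q^m$ with $a \wedge b \notin D' \otimes \Q$;
\item[(b)] for some prime $p$ dividing the order of the torsion subgroup of $\Lambda^2 L / D'$, there is a solution $a,b \in \Z_{(p)}^m$ such that $a \wedge b$ lies in $D' \otimes \Q$ but not in $D' \otimes \Z_{(p)}$.
\end{itemize}
The ring $\Z_{(p)}$ has an existential definition in $\Q$ that can be computed from $p$ (this goes back to \cite{Rob49}, see also \cite{EMPS17}). So does its complement, since $t \notin \Z_{(p)}$ if and only if $ptt'=1$ for some $t' \in \Z_{(p)}$. Hence the oracle decides (a) and (b). If $D' \neq D(L)$, we search for an integer solution that enlarges $D'$, and repeat. An increasing chain of subgroups of $\Lambda^2 L$ stabilizes, so the process ends with $D'=D(L)$.
\end{proof}

% =========================================================

\section{Proof of main result}
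\label{secMain}

\subsection{}
Let $L$ be a subgroup of $\R^3$. The conclusion of Lemma \ref{lemVanish} fails as soon as a line meets $L$ in a group of rank two, and this produces a new obstruction to equidecomposability. Put
\[
E = \bigoplus_\ell \Lambda^2 L_\ell,
\]
where $\ell$ runs through the lines through the origin, and let $\Sigma : E \to \Lambda^2 L$ be the sum of the components. We call $c = (c_\ell) \in E$ a \emph{relation} if $\Sigma c = 0$. A relation is \emph{planar} if the lines with $c_\ell \neq 0$ lie in one plane. Let $R_0$ be the subgroup of $E$ generated by the planar relations.

\begin{prop}
\label{propRelation}
For every relation $c$ there is an integer combination $P$ of tetrahedra with vertices in $L$, such that $\vol(P)=0$, $\delta P = 0$, and
\begin{enumerate}
\item if $c \in R_0$, then $P=0$ in $\P_L$;
\item if $P=0$ in $\P_L$, then $6c \in R_0$.
\end{enumerate}
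If $L$ is generated by finitely many algebraic vectors, then $P$ can be computed from $c$.
\end{prop}

\begin{proof}
Write $K' = K'(\R^3)$. Represent each nonzero $c_\ell$ by a $2$-cycle $\zeta_\ell$ in $K'(\ell)$, take $\zeta_\ell=0$ for the other lines, and put $\zeta = \sum \zeta_\ell$. Since $\Sigma c = 0$, we have $\zeta = \partial z_0$ for some $z_0 \in K'_3$. The element $W(z_0)$ lies in $\Lambda^3 L$, so it is the class of a $3$-cycle $z_1$ in $K'$. By \eqref{eq:class}, the chain $z = 6z_0 - z_1$ satisfies
\begin{equation}
\label{eq:z}
\partial z = 6 \zeta, \quad W(z) = 0.
\end{equation}
Let $z \in K'_3$ be any solution of \eqref{eq:z}. If $L$ is finitely generated, one can be found by search. We lift $z$ to $C_3$ and put $P = \chi(z)$. Then $\vol(P) = \frac16 \det W(z) = 0$, and $\delta P = 0$ because $\partial z \in K^{(1)}$.

(i) Suppose that $c = \sum_U c^U$, where $c^U$ is a relation supported in the plane $U$. Represent its components by cycles $\zeta^U_\ell$ in $K'(\ell)$. The cycle $\sum_\ell \zeta_\ell^U$ has class zero in $\Lambda^2 L_U$, so it is a boundary in $K'(U)$. Likewise, $\zeta_\ell - \sum_U \zeta^U_\ell$ is a boundary in $K'(\ell)$. Adding up, we get $\zeta = \partial y$, where $y$ is a combination of coplanar tuples of points of $L$. In particular $W(y) \in D(L)$ and $\chi(y)=0$. By \eqref{eq:z} and \eqref{eq:class}, $z - 6y$ is a cycle with class $-W(y)$. Hence in $\P_L$ we have
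\[
P = \chi(z - 6y) = -\Pi(W(y)) = 0.
\]

(ii) The complex $K^{(0)}$ has no homology in positive degrees, and the same is true inside every flat. So \eqref{eq:split} gives
\begin{equation}
\label{eq:lines}
\Ho_2(K^{(1)}) = \bigoplus_F \Ho_2(K(F)) = \bigoplus_F \Lambda^2 L_F,
\end{equation}
where $F$ runs through representatives of the orbits of affine lines. Define $\rho : \Ho_2(K^{(1)}) \to E$ by mapping the summand of $F$ identically onto the summand of the parallel line through the origin. Then $\rho[\zeta] = c$, and $\Sigma \rho$ is the map induced by the inclusion $K^{(1)} \subset K$.

Suppose that $P=0$ in $\P_L$. By \eqref{eq:dupont}, $z$ differs by a boundary from a chain $y \in K^{(2)}$, so $\partial y = 6\zeta$. Write $y = \sum_G y_G$ with $y_G \in K(G)$, where the planes $G$ belong to distinct orbits. Since $\partial y \in K^{(1)}$, the direct sum \eqref{eq:split} with $j=2$ shows that each $\partial y_G$ lies in $K(G)^{(1)}$. Put $c^G = \rho[\partial y_G]$. By \eqref{eq:lines} applied in $G$, this element is supported on lines parallel to $G$. It is a relation, because $\partial y_G$ is a boundary in $K$. Thus $6c = \sum_G c^G \in R_0$.
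\end{proof}

\subsection{}
We now choose $L$ so that membership in $R_0$ is undecidable. Mihailova \cite{Mih58} proved that the direct product of two free groups of rank two has a finitely generated subgroup with undecidable membership problem. This product embeds in $\SL_4(\Z)$ by block diagonal matrices. So there is a finitely generated subgroup $\Gamma$ of $\SL_4(\Z)$ such that no algorithm decides whether a given $g \in \SL_4(\Z)$ lies in $\Gamma$. Fix generators $\gamma_1, \dots, \gamma_k$ of $\Gamma$, where $\gamma_1 = 1$ is the identity matrix and $k \geq 2$.

We regard $\Q^{17}$ as the space of pairs $s=(t,h)$, where $t \in \Q$ and $h$ is a rational $4 \times 4$ matrix. Let $\Gamma$ act on it by $\gamma(t,h) = (t, \gamma h)$. Put
\[
S = (\Q^{17})^{\otimes k}, \quad Y = \{ r \, s^{\otimes k} : r \in \Q, \ s \in \Q^{17} \}.
\]
The set $Y$ consists of the symmetric tensors that have rank at most one as matrices in $\Q^{17} \otimes (\Q^{17})^{\otimes (k-1)}$. It is therefore the zero set of finitely many quadratic forms, namely $2 \times 2$ minors and squares of linear forms. The sum of two nonproportional elements of $Y$ has rank two, so $Y$ contains no two-dimensional linear subspace.

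Let $\alpha : S \to \Q$ be the coordinate for which $\alpha((t,h)^{\otimes k}) = t^k$. Let $\beta : S \times S \to (\Lambda^2 \Q^{17})^{\otimes k}$ be the bilinear map given by
\[
\beta(s_1 \otimes \cdots \otimes s_k, \ s'_1 \otimes \cdots \otimes s'_k) = (\gamma_1 s_1 \wedge s'_1) \otimes \cdots \otimes (\gamma_k s_k \wedge s'_k).
\]
For nonzero $s$ and $s'$ we have
\begin{equation}
\label{eq:edge}
\beta(s^{\otimes k}, s'^{\otimes k}) = 0 \iff \text{$s'$ is proportional to $\gamma_j s$ for some $j$.}
\end{equation}

Identify $\Q^3 \times S \times S$ with $\Q^n$, and let $X$ be the set of points $(x,a,b)$ such that
\begin{equation}
\label{eq:X}
\begin{gathered}
a, b \in Y, \quad \beta(a,b) = 0, \\
x_i^2 = \big(\alpha(a) + i \, \alpha(b)\big)^2 \quad (i=1,2,3).
\end{gathered}
\end{equation}
This is the zero set of finitely many rational quadratic forms. From now on, $L \subset \R^3$ is the group attached to these forms in Section \ref{secQuadrics}.

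For nonzero $w \in X \cap \Z^n$, let $\gen{w} \in E$ be the element whose only nonzero component is $w^{\otimes 3}$, on the line $\R Mw$. By Lemma \ref{lemLines} and \eqref{eq:cubes}, a basis of $E$ is given by the elements $\gen{w}$, where $w$ runs through the primitive vectors in $X \cap \Z^n$, taken up to sign.

For $g \in \SL_4(\Z)$ put $a_g = (1,g)^{\otimes k}$, so that $\alpha(a_g)=1$, and define
\[
u(g) = \sum_{\eps \in \{\pm1\}^3} \eps_1 \eps_2 \eps_3 \, \gen{ (\eps_1, \eps_2, \eps_3, a_g, 0) } .
\]
By \eqref{eq:polar} we have $\Sigma u(g) = \tau$ for every $g$. Hence
\[
c(g) = 6 u(g) - 6 u(1)
\]
is a relation. The next two lemmas show that it detects membership in $\Gamma$.

\begin{lem}
\label{lemYes}
If $g \in \Gamma$, then $c(g) \in R_0$.
\end{lem}

\begin{proof}
Let $h \in \SL_4(\Z)$, and let $h' = \gamma_j h$ for some $j$. By \eqref{eq:edge} and \eqref{eq:X}, the point
\[
w_\eps(p,q) = \big( \eps_1(p+q), \ \eps_2(p+2q), \ \eps_3(p+3q), \ p \, a_h, \ q \, a_{h'} \big)
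\]
lies in $X \cap \Z^n$ for all integers $p,q$, and it depends linearly on $(p,q)$. The tensor $w_\eps(p,1)^{\otimes 3}$ is a cubic polynomial in $p$ with leading coefficient $w_\eps(1,0)^{\otimes 3}$. Taking its third difference, we see that
\begin{equation}
\label{eq:third}
\begin{aligned}
&\gen{w_\eps(0,1)} - 3 \gen{w_\eps(-1,1)} + 3 \gen{w_\eps(-2,1)} \\
&\qquad - \gen{w_\eps(-3,1)} - 6 \gen{w_\eps(1,0)}
\end{aligned}
\end{equation}
is a relation. It is planar, because the five vectors span a two-dimensional space.

Multiply \eqref{eq:third} by $\eps_1\eps_2\eps_3$ and sum over $\eps$. For $i=1,2,3$ the point $w_\eps(-i,1)$ does not depend on $\eps_i$, so the three middle terms contribute zero. We obtain $v(h') - 6u(h) \in R_0$, where
\[
v(h') = \sum_{\eps} \eps_1 \eps_2 \eps_3 \, \gen{ (\eps_1, 2\eps_2, 3\eps_3, 0, a_{h'}) }
\]
depends only on $h'$. The same argument with the generator $\gamma_1=1$ gives $v(h') - 6u(h') \in R_0$. Hence $6u(\gamma_j h) - 6u(h) \in R_0$ for all $h$ and $j$. Since the $\gamma_j$ generate $\Gamma$, the lemma follows.
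\end{proof}

\begin{lem}
\label{lemNo}
If $g \notin \Gamma$, then no nonzero integer multiple of $c(g)$ lies in $R_0$.
\end{lem}

\begin{proof}
Define the \emph{label} of a nonzero element $r s^{\otimes k}$ of $Y$ to be the $\Gamma$-orbit of the line $\Q s$. If $w=(x,a,b)$ is a nonzero point of $X$, then $(a,b) \neq (0,0)$ by the last equations in \eqref{eq:X}. We give $w$ the label of $a$ or of $b$, whichever is nonzero. If both are nonzero, their labels agree by \eqref{eq:edge}.

We claim that the label is constant on the support of a nonzero planar relation $\sum m_i \gen{w_i}$. Here the $m_i$ are nonzero and the $w_i$ are pairwise nonproportional. There are at least three terms, because the tensor cubes of two nonproportional vectors are linearly independent. By Lemma \ref{lemLines}(ii), the $w_i$ span a two-dimensional subspace $T$ of $\Q^n$. A quadratic form on $T$ with three pairwise nonproportional zeros vanishes identically. Therefore $T \subset X$.

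The projections of $T$ to the two copies of $S$ are linear subspaces contained in $Y$, so each has dimension at most one. On the other hand, the map $(x,a,b) \mapsto (a,b)$ is injective on $T$. Its image is thus $\Q a \times \Q b$ for some nonzero $a,b \in Y$ with $\beta(a,b)=0$. Every nonzero point of $T$ has the common label of $a$ and $b$, and the claim follows.

Let $\Sigma_1 : E \to \Lambda^2 L$ be the sum of the components on those lines $\R Mw$ for which $w$ has the same label as $a_1$. By the claim, $\Sigma_1$ vanishes on every planar relation, and hence on $R_0$. Now $a_g$ and $a_1$ have the same label only if $(1,g)$ is proportional to $(1,\gamma)$ for some $\gamma \in \Gamma$, that is, only if $g \in \Gamma$. So for $g \notin \Gamma$ we have $\Sigma_1 c(g) = -6\tau$, an element of infinite order.
\end{proof}

\subsection{}
It remains to combine these facts.

\begin{proof}[Proof of Theorem \ref{thmMain}]
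First let $d=3$. Apply to $L$ the linear map that takes the first three columns of $M$ to the standard basis. This does not affect relations or their planarity. The new group, again denoted by $L$, is dense, contains $\Z^3$, and is generated by finitely many algebraic vectors. Let $I=[0,1]^3$.

Given $g \in \SL_4(\Z)$, compute the element $P$ provided by Proposition \ref{propRelation} for the relation $c(g)$. By Lemmas \ref{lemYes} and \ref{lemNo}, $P = 0$ in $\P_L$ if and only if $g \in \Gamma$.

Translate the tetrahedra of $P$, repeated according to their multiplicities, by vectors from $L$ so that they become disjoint from each other and from $I$. Then $P = [A^+] - [A^-]$ in $\P_L$, where $A^+$ and $A^-$ are algebraic polytopes of equal volume. By Lemma \ref{lemZylev}(i) there is a polytope $Z \subset A^+ \cup I$ with $Z \sim_L A^-$. The grid used in the proof of that lemma can be found by search, so $Z$ can be computed and is algebraic. Let $A$ be the closure of $(A^+ \cup I) \setminus Z$. This is an algebraic polytope, computed from $g$, and
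\[
[A] - [I] = P \quad \text{in $\P_L$.}
\]
By Lemma \ref{lemZylev}(ii), $A \sim_L I$ if and only if $g \in \Gamma$, and no algorithm decides the latter condition. Moreover, $\vol(A)=1$ and $\delta [A] = \delta [I] = 0$ for every $g$. So by \eqref{eq:recursion}, $A$ has the same Hadwiger functionals as $I$.

For $d>3$, use the group $L \times \Z^{d-3}$ and the polytopes $A \times [0,1]^{d-3}$. If $A \sim_L I$, then this product is equidecomposable with $[0,1]^d$. Conversely, in any such equidecomposition the last $d-3$ coordinates of the translation vectors must vanish. Intersecting with $\R^3 \times \{t\}$ for a generic $t \in [0,1]^{d-3}$ then gives $A \sim_L I$. Finally, the product has volume one and lies in the kernel of $\delta$: the facets coming from $A$ cancel because $\delta[A]=0$, and the others cancel in opposite pairs. It therefore has the same Hadwiger functionals as the cube.
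\end{proof}

% =========================================================

\section{Remarks}

In Theorem \ref{thmPlane}, density is needed only for Lemma \ref{lemZylev}. For an arbitrary subgroup of $\R^2$, the same conditions characterize the equality $[A]=[B]$ in $\P_L$. This is the stable form of equidecomposability discussed in \cite[Section 5]{LL19}. Theorem \ref{thmClass} does not assume density either. If $L$ is a lattice, then the image of $\Pi$ consists of the multiples of a fundamental parallelepiped, and one recovers the characterization of lattice multi-tiles due to Lev and Liu.

The group in Theorem \ref{thmMain} has very large rank, and the polytopes $A$ need not be convex. We do not know the least rank for which undecidability occurs, nor whether it occurs for pairs of convex polytopes.

% =========================================================

\end{document}
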